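\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Twisted Torus Periods and Uniform Subconvexity for $\mathrm{GL}(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

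\begin{abstract}
We give a short proof of L.~Yang's explicit subconvex bounds for $\mathrm{GL}_2$ over a number field $F$, in every range of the conductor of the central character. It uses no spectral reciprocity formula, regularized integral, relative trace formula, character sum estimate or earlier subconvex bound. The main step is to amplify a twisted torus period of an arbitrary smooth function, without first expanding that function in eigenforms. The argument also improves the uniform saving from $1/120$ to $5/512$: for every unitary cuspidal representation $\pi$ of $\mathrm{GL}_2/F$,
\[
L(1/2,\pi)\ll_{F,\varepsilon}C(\pi)^{\frac14-\frac5{512}+\varepsilon}.
\]
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_2$ over a number field $F$, with central character $\omega$ and analytic conductor $C(\pi)$. Michel and Venkatesh \cite{MV10} were the first to improve the convexity bound
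\[
L(1/2,\pi)\ll_{F,\varepsilon}C(\pi)^{\frac14+\varepsilon}
\]
in all aspects at once, and Wu \cite{Wu22} made their saving explicit. Yang \cite[Theorem B]{Yan26} recently proved a hybrid bound in $C(\pi)$ and $C(\omega)$ which gives the uniform saving $1/120$. We prove a stronger bound by a simpler argument.

\subsection{The Subconvex Bound}
Let $0\le\vartheta\le 7/64$ be an admissible exponent towards the Ramanujan conjecture, and put $\kappa=1/2-\vartheta$.

\begin{thmx}\label{thmA}
Let $Q=C(\omega)$ and $R=C(\pi)/C(\omega)$. Then
\begin{equation}\label{main}
L(1/2,\pi)\ll_{F,\varepsilon}C(\pi)^{\frac14+\varepsilon}
\min\Big\{R^{-\frac{\kappa}{12}},\ R^{-\frac{\kappa}{10}}Q^{-\frac{\kappa}{40}}+C(\pi)^{-\frac{\kappa}{16}}\Big\}.
\end{equation}
\end{thmx}

\begin{cor}[Uniform Subconvexity]\label{cor1}
For every $j\ge0$,
\[
L^{(j)}(1/2,\pi)\ll_{F,j,\varepsilon}C(\pi)^{\frac14-\frac{1-2\vartheta}{80}+\varepsilon}.
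\]
For $\vartheta=7/64$ the saving is $5/512>1/103$.
\end{cor}

\begin{cor}\label{cor2}
With no restriction on $Q$ and $R$,
\begin{equation}\label{yang}
L(1/2,\pi)\ll_{F,\varepsilon}C(\pi)^{\frac14+\varepsilon}
\min\Big\{R^{-\frac{\kappa}{12}},\ R^{-\frac{\kappa}{15}}Q^{-\frac1{120}}\Big\}.
\end{equation}
This contains all six bounds of \cite[Theorem B]{Yan26}.
\end{cor}

The field $F$ is fixed throughout. We bypass the reciprocity formula of \cite{Yan26} and do not reprove it.

\subsection{Spectral Expansion vs.\ Unfolding}
The value $L(1/2,\pi)^2$ is the period of a cusp form against two Eisenstein series $E_1$ and $E_2$, the second with central character $\omega$. Amplification and Cauchy--Schwarz lead to integrals
\begin{equation}\label{four}
\int\varphi\cdot E_2\,\overline{\bd E_2},\qquad\varphi=\overline{E_1}\,\bd E_1,
\end{equation}
where $\bd$ is a Hecke translation of norm $M$, so that $\varphi$ has level $M$.

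In \cite{MV10,Wu22,Yan26} this integral is regularized and expanded spectrally. Each form $\pi'$ of level $M$ then contributes a factor $L(1/2,\pi'\times\omega)$, for which a separate subconvex bound is needed. This reduction goes back to Michel \cite{Mic04}. It also underlies the saving $1/128$ of Blomer and Khan \cite{BK19} at prime level over $\mathbb{Q}$, and the Rankin--Selberg bound of \cite{HY26}. To reach $1/120$, Yang estimates twenty-four correction terms in a reciprocity formula, and refines the relative trace formula of \cite{Yan23} at square levels using the Riemann hypothesis over finite fields.

We make two changes. First, we truncate $E_1$ and replace $E_2$ by an incomplete Eisenstein series. Both become bounded, so nothing has to be regularized. Second, we unfold \eqref{four} in place of expanding it. This leaves a constant term and an average of $\omega$-twisted torus periods of $\varphi$ itself. Proposition \ref{torus} bounds such a period by
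\[
M^{\frac18}Q^{-\frac\kappa4}+M^{\frac12}Q^{-\kappa}
\]
times an $L^2$-Sobolev norm of $\varphi$. No triangle inequality over the forms of level $M$ is taken, which accounts for the better exponent.

Beyond the standard theory of automorphic forms on $\mathrm{GL}_2$, the proof uses two published estimates: the bound towards the Ramanujan conjecture, and the Rankin--Selberg bound for Hecke eigenvalues on average. They are stated in \S\ref{input}.

\subsection{Sources of the Method}
The period approach and the shape of the test vectors come from \cite{Ven10,MV10}; see also \cite{JN19} for analytic newvectors. The amplifier in \S\ref{final} is that of Duke, Friedlander and Iwaniec \cite{DFI02}. Bounding a twisted torus period by translation along the torus, Cauchy--Schwarz and equidistribution is Venkatesh's method \cite{Ven10,MV10}. For a fixed cusp form, Wu \cite{Wu14} obtained from it the saving $Q^{-\kappa/4}$. Truncated and incomplete Eisenstein series are classical, and the latter are used for subconvexity in \cite{Nel21}.

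What we add is the application of Venkatesh's method directly to \eqref{four}, and a splitting into large and small values that gives the level dependence above.

\subsection{Outline of the Paper}
\begin{itemize}
\item Part 1 does not involve $\pi$. In \S\ref{prelim} we collect mixing and Sobolev estimates, and in \S\ref{periods} we bound twisted torus periods.
\item In Part 2 we choose the automorphic data (\S\ref{data}), reduce $L(1/2,\pi)^2$ to a period (\S\ref{lower}), bound \eqref{four} (\S\ref{upper}), and amplify (\S\ref{final}).
\end{itemize}

\subsection{Notation}
\subsubsection{Fields and Groups}
Let $\A$ be the adele ring of $F$, $|\cdot|$ the idelic norm, $N_F$ the norm of ideals and $D_F$ the absolute discriminant. At a finite place $v$ we write $\OO_v$, $\fp$, $\varpi$ and $p=N_F(\fp)$ for the integers, the prime, a uniformizer and the residue cardinality.

Let $G=\mathrm{GL}_2$, $\overline G=\mathrm{PGL}_2$ and $X=\overline G(F)\backslash\overline G(\A)$. Put
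\[
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
w=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Let $A=\{a(y)\}$ and $N=\{n(x)\}$, let $B$ be the upper triangular group, and let $B_\infty^-=\{a(y)\bar n(x)\}\subset G(F_\infty)$. Let $K=K_\infty K_f$ be the standard maximal compact subgroup. At finite places $K_v$ and $\OO_v^\times$ have volume $1$.

The height is $\hgt(g)=|\det g|/\|(0,1)g\|^2$, where $\|\cdot\|=\prod_v\|\cdot\|_v$ is the usual $K$-invariant norm. For an ideal $\fn=\prod\fp^{l}$ we always write
\[
M=N_F(\fn),\qquad\bd=\prod_{v\mid\fn}a(\varpi^{-l}),\qquad K_0(\fn)=K_f\cap\bd K_f\bd^{-1}.
\]

A \emph{modulus} is an idele $b$ such that $|b_v|_v\le1$ for all $v$, and $b_v$ is a power of $\varpi$ for finite $v$. We write $v\mid b$ if $v$ is finite and $b_v\ne1$. We write $q\mid b$ if $b/q$ is a modulus.

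\subsubsection{Functions on $X$}
We write $(gu)(x)=u(xg)$ and $\alpha\star u=\int\alpha(g)\,gu\,dg$. The constant term of $u$ is $u_N$. The projection of $u$ to the span of the characters $\chi\circ\det$ is $u_\res$, and $L_0^2\subset L^2(X)$ is the space where $u_\res=0$.

Every compact open subgroup below has determinant $\prod_v\OO_v^\times$. For functions on $X$ invariant under such a group, only $O_F(1)$ characters occur in $u_\res$, so $\|u_\res\|_\infty\ll\|u\|_1$.

The Hecke operators $T_\fa$ are multiplicative in $\fa$. On $K_v$-invariant functions,
\begin{equation}\label{hecke}
U_j:=\sum_{x\bmod\fp^j}n(x)a(\varpi^j),\qquad
T_{\fp^j}=p^{-\frac j2}\sum_{i=0}^j\operatorname{diag}(1,\varpi^i)U_{j-i}.
\end{equation}
We put $T_{\fp^{-1}}=0$.

\subsubsection{Other Conventions}
Let $C$ be a large parameter; in Part 2, $C\asymp C(\pi)$. All ideals and moduli have norm between $C^{-O(1)}$ and $C^{O(1)}$. We write $x\lesssim y$ for $|x|\ll_{F,\varepsilon}C^{O(\varepsilon)}y$, and use the divisor bound without comment.

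The letter $D$ denotes a left-invariant Archimedean differential operator with bounded order and bounded coefficients. Let $S_m(u)$ be the sum of $\|Du\|_2$ over the monomials of degree at most $m$ in a fixed basis of the Lie algebra. This norm involves no derivatives at finite places. A \emph{test function} has support in a fixed compact set and bounded $C^m$-norm.

We suppress the orders and write $S$ for $S_m$. Each statement holds once the orders of the test functions, and of the norms on its right-hand side, are large enough in terms of the order on its left-hand side.

\part{Twisted Torus Periods}

\section{Mixing and Sobolev Estimates}\label{prelim}

\subsection{Spectral Input}\label{input}
The space $L_0^2$ is the sum of the cuspidal and the continuous spectrum, and the latter is tempered \cite{GJ79}. By \cite{BB11}, $\vartheta=7/64$ is admissible at all places. We use three standard consequences; see \cite[\S2.5]{MV10} or \cite[\S2.9]{Wu14} for the decay of matrix coefficients. In each, the functions are $K_v$-invariant at the finite places where the operator acts.

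For $u\in L_0^2$, $u'\in L^2(X)$ and a modulus $b$,
\begin{align}
\|T_\fa u\|_2&\lesssim N_F(\fa)^\vartheta\|u\|_2,\label{ram}\\
\langle a(b)u,u'\rangle&\lesssim|b|^\kappa S(u)S(u').\label{mix}
\end{align}
For $u$ in the continuous spectrum, with any unitary central character,
\begin{equation}\label{temp}
\langle u',\bd u\rangle\lesssim M^{-\frac12}\|u\|_2\|u'\|_2.
\end{equation}

For a unitary cuspidal representation $\pi'$ of $\mathrm{GL}_2/F$, the Rankin--Selberg bound (due to Iwaniec over $\mathbb Q$; see \cite{Bru06} in general) gives
\begin{equation}\label{RS}
\sum_{N_F(\fa)\le Z}|\lambda_{\pi'}(\fa)|^2\ll Z^{1+\varepsilon}C(\pi')^\varepsilon,
\qquad L(1,\pi',\mathrm{Ad})\ll C(\pi')^\varepsilon.
\end{equation}
The first bound is trivial for unitary Eisenstein series. On $X$, the Archimedean conductor is bounded by a polynomial in the Casimir eigenvalues. Hence Plancherel and Cauchy--Schwarz give, for $K_0(\fn)$-invariant $u\in L_0^2$,
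\begin{equation}\label{avg}
\sum_{N_F(\fa)\le Z,\ (\fa,\fn)=1}S(T_\fa u)\lesssim Z\,S(u).
\end{equation}

Finally, $u\mapsto u_N$ is a bounded map from $L_0^2$ to $L^2(N(\A)A(F)\backslash\overline G(\A))$. This is dual to the Plancherel formula for incomplete Eisenstein series \cite[\S\S3--4]{GJ79}. The measure on the target is $|y|^{-1}d^\times y\,dk$. The Sobolev inequality in $(y,k)$ therefore gives, for $K_0(\fn)$-invariant $u\in L_0^2$,
\begin{equation}\label{const}
u_N(g)\lesssim\big(M\hgt(g)\big)^{\frac12}S(u).
\end{equation}

\subsection{Smoothing}
Let $\mathcal G$ be one of $\overline G(F_\infty)$, $B_\infty^-$ and $N(F_\infty)$. For each $m$ there are finitely many operators $D_i$ on $\mathcal G$, and functions $\alpha_i\in C_c^m(\mathcal G)$ supported as near the identity as we wish, such that
\begin{equation}\label{par}
u=\sum_i\alpha_i\star D_iu
\end{equation}
for all smooth $u$. Indeed, on $\mathbb R$ the Dirac mass equals $\beta_1^{(m+2)}+\beta_2$, where $\beta_1$ is a cutoff of $\max(x,0)^{m+1}/(m+1)!$ and $\beta_2\in C_c^\infty$. Take products in local coordinates, and write the coordinate derivatives as smooth combinations of left-invariant ones.

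We shall often use that, for a modulus $b$ and an operator $D$ on $B_\infty^-$,
\begin{equation}\label{contract}
D\,a(b)=a(b)D'
\end{equation}
with $D'$ again bounded. This follows from $a(b)^{-1}\bar n(x)a(b)=\bar n(bx)$.

\begin{lemma}\label{smooth}
Let $q\in F_\infty$ and $r\in F_\infty^\times$ have all components of absolute value at most $1$. Let $\beta$ be a test function supported near $0\in F_\infty$. For $u\in L_0^2$, the function
\[
\psi=\int_{F_\infty}\beta(x)\,n(x)a(1+qx)a(r)u\,dx
\]
satisfies $S(\psi)\lesssim|r|^\kappa S(u)$.
\end{lemma}
\begin{proof}
Apply \eqref{par} on $B_\infty^-$ to $a(r)u$, and then \eqref{contract}. The map $(x,b)\mapsto n(x)a(1+qx)b$ is a chart near the identity of $\overline G(F_\infty)$, uniformly in $q$. Hence $\psi=\sum_if_i\star a(r)D_i'u$ with test functions $f_i$ on $\overline G(F_\infty)$. The same then holds for $D\psi$.

For $u'\in L^2(X)$, the pairing $\langle D\psi,u'\rangle$ is thus a sum of terms $\langle a(r)D_i'u,f_i'\star u'\rangle$ with test functions $f_i'$. Since $S(f_i'\star u')\ll\|u'\|_2$, the lemma follows from \eqref{mix}.
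\end{proof}

\subsection{A Pointwise Bound}
For all $g\in G(\A)$ and $h>0$,
\begin{equation}\label{count}
\#\{\gamma\in B(F)\backslash G(F):\ \hgt(\gamma g)\ge h\}\ll1+h^{-1},
\end{equation}
and there is at most one such coset if $h>1$. To see this, let $x,x'$ be the bottom rows of $\gamma g,\gamma'g$ for distinct cosets. The product formula gives
\[
\prod_v\frac{|\det(x,x')|_v}{\|x\|_v\|x'\|_v}=\big(\hgt(\gamma g)\hgt(\gamma'g)\big)^{\frac12}\ge h.
\]
Each factor is at most $1$, hence at least $h$. At a fixed Archimedean place, the corresponding points of $\mathbb P^1(F_v)$ are therefore the centres of disjoint balls of measure $\gg h$.

Define
\[
\nu(g)=\big(1+\hgt(wg)^{-1}\big)\big(1+\hgt(g\bd)^{-1}\big).
\]
Then
\begin{equation}\label{shift}
\nu(a(y)g)\le\max(|y|,|y|^{-1})\,\nu(g).
\end{equation}

\begin{lemma}\label{sob}
If $u$ is a function on $X$ invariant under an open subgroup $J\subset K_0(\fn)$, then $|u(g)|^2\ll[K_f:J]\,\nu(g)\,S(u)^2$.
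\end{lemma}
\begin{proof}
By \eqref{par}, $|u(g)|^2\ll[K_f:J]\sum_i\int_{g\Omega J}|D_iu|^2$ for a fixed compact set $\Omega\subset\overline G(F_\infty)$. It remains to show that $O(\nu(g))$ elements $\gamma\in\overline G(F)$ lie in $g\Omega\Omega^{-1}Jg^{-1}$.

Such a $\gamma$ satisfies $\hgt(w\gamma g)\asymp\hgt(wg)$ and $\hgt(\gamma g\bd)\asymp\hgt(g\bd)$. By \eqref{count}, there are $O(\nu(g))$ choices for the pair $(B(F)w\gamma,B(F)\gamma)$. Two elements with the same pair differ by some $a(\xi)$ with $\xi\in F^\times$. This element is conjugate into a fixed compact set. So $\xi$ is a unit with bounded conjugates, which leaves $O(1)$ choices.
\end{proof}

\section{Bounds for Twisted Torus Periods}\label{periods}

Let $\omega$ be a unitary Hecke character. A modulus $q$ is \emph{adapted} to $\omega$ if its finite part is the conductor of $\omega$, and $x\mapsto\omega_\infty(1+q_\infty x)$ has bounded derivatives on a fixed neighbourhood of $0$.

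Fix $\fn$. All moduli in this section are prime to $\fn$. For a modulus $b$, define $\sigma(b)\in G(\A)$ by $\sigma(b)_v=n(1)a(b_v)$ if $v\mid b$ or $v\mid\infty$, and $\sigma(b)_v=1$ otherwise. A \emph{base point} is an element $g\in\overline G(\A)$ that is diagonal at every place not dividing $\fn$. For a test function $h$ on $\mathbb R_{>0}$, put
\[
P_{\omega,b}(u;g,h)=\int_{F^\times\backslash\A^\times}u\big(a(y)g\sigma(b)\big)\,\omega(y)h(|y|)\,d^\times y.
\]

\begin{prop}\label{torus}
Let $q$ be adapted to $\omega$, let $q\mid b$, and let $\fr$ be the ideal of $b/q$. For $K_0(\fn)$-invariant $u\in L_0^2$,
\begin{equation}\label{eqtorus}
P_{\omega,b}(u;g,h)\lesssim\Delta\,\nu(g)^{\frac12}\,|b_\infty/q_\infty|^\kappa\,N_F(\fr)^{-\frac12}\sum_{\fa\mid\fr}S(T_\fa u),
\end{equation}
where $\Delta=M^{1/8}|q|^{\kappa/4}+M^{1/2}|q|^\kappa$.
\end{prop}

\subsection{Lowering the Modulus}
\begin{lemma}\label{lowering}
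Let $q$, $b$ and $\fr$ be as above. Let $J=\prod J_v\subset K_0(\fn)$ be open, with $J_v=K_v$ for $v\mid b$. Suppose that, for some $\Delta>0$,
\begin{equation}\label{hyp}
P_{\omega,q}(\psi;g,h)\lesssim\Delta\,\nu(g)^{\frac12}S(\psi)
\end{equation}
for all $J$-invariant $\psi\in L_0^2$ and all $g$ and $h$. Then \eqref{eqtorus} holds with this $\Delta$ for all $J$-invariant $u\in L_0^2$.
\end{lemma}
\begin{proof}
Consider a finite place with $b_v=\varpi^j$, $q_v=\varpi^r$ and $j>r$. Averaging the substitution $y\mapsto y\xi$ over $\xi\in\OO_v^\times$ replaces $\sigma(b)_v$ by the operator
\[
V_j=\avg_{\xi\in\OO_v^\times}\omega_v(\xi)\,n(\xi)a(\varpi^j).
\]
We claim the following classical identities on $K_v$-invariant functions on $X$:
\begin{align*}
V_j&=p^{-\frac{j-r}2}\,V_rT_{\fp^{j-r}}&&(r\ge1),\\
V_j&=\frac{p^{-j/2}}{1-p^{-1}}\Big[T_{\fp^j}-p^{-\frac12}\big(a(\varpi)+a(\varpi^{-1})\big)T_{\fp^{j-1}}+p^{-1}T_{\fp^{j-2}}\Big]&&(r=0).
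\end{align*}
By \eqref{hecke},
\begin{equation}\label{UT}
U_j=p^{\frac j2}T_{\fp^j}-p^{\frac{j-1}2}a(\varpi^{-1})T_{\fp^{j-1}}.
\end{equation}
If $r\ge1$, then $V_j=p^{r-j}V_rU_{j-r}$. Also $V_ra(\varpi^{-1})=0$, because $n(\xi)a(\varpi^{r-1})K_v$ depends only on $\xi\bmod\fp^{r-1}$, while $\omega_v$ has conductor $\fp^r$. If $r=0$, then $(p^j-p^{j-1})V_j=U_j-a(\varpi)U_{j-1}$. Both identities follow.

Apply them at each $v\mid\fr$, and absorb the factors $a(\varpi^{\pm1})$ into $g$. By \eqref{shift}, each such factor multiplies $\nu(g)^{1/2}$ by at most $p^{1/2}$, which its coefficient $p^{-1/2}$ cancels. This reduces the lemma to the case $\fr=(1)$.

In that case, let $\beta$ be a fixed bump function of integral $1$ supported near $0\in F_\infty$. At infinity,
\[
a(1+qx)\,n(1)a(b)=n(1)a(q)\cdot n(x)a(1+qx)a(b/q).
\]
Average the substitution $y\mapsto y(1+q_\infty x)$ against $\beta$. Write $h(Y)=\int\widehat h(\tau)Y^{i\tau}d\tau$, and let the test function $h_+$ equal $1$ on a sufficiently large interval. We obtain
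\[
P_{\omega,b}(u;g,h)=\int_{\mathbb R}\widehat h(\tau)\,P_{\omega,q}(\psi_\tau;g,h_+|\cdot|^{i\tau})\,d\tau.
\]
Here $\psi_\tau$ is the function of Lemma \ref{smooth} with $r=b_\infty/q_\infty$ and with weight $\beta(x)\omega_\infty(1+q_\infty x)|1+q_\infty x|^{i\tau}$. Apply that lemma and \eqref{hyp}. The decay of $\widehat h$ absorbs the polynomial dependence on $\tau$.
\end{proof}

\begin{cor}[Equidistribution]\label{equi}
Let $q$ be any modulus. Let $u$ be invariant under an open subgroup $J=\prod J_v\subset K_0(\fn)$ with $J_v=K_v$ for $v\mid q$. Then
\[
P_{\mathbf1,q}(u;g,h)\lesssim\|u_\res\|_\infty+|q|^\kappa\big([K_f:J]\nu(g)\big)^{\frac12}S(u).
\]
\end{cor}
\begin{proof}
Apply Lemma \ref{lowering} to $u-u_\res$, with $(\omega,q,b)$ replaced by $(\mathbf1,1,q)$. By Lemma \ref{sob}, its hypothesis holds with $\Delta=[K_f:J]^{1/2}$. Then use \eqref{ram}.
\end{proof}

\subsection{Proof of Proposition \ref{torus}}
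Put $\eta=(M\nu(g))^{1/2}|q|^\kappa$. By Lemma \ref{lowering}, it suffices to show that
\[
P_{\omega,q}(\psi;g,h)\lesssim(\eta^{\frac14}+\eta)S(\psi)
\]
for $K_0(\fn)$-invariant $\psi\in L_0^2$. By \eqref{par}, it is enough to prove the bound $\eta^{1/4}+\eta$ for $\psi=\alpha\star\psi_0$. Here $\alpha$ is a test function on $\overline G(F_\infty)$, and $\psi_0\in L_0^2$ is $K_0(\fn)$-invariant with $\|\psi_0\|_2\le1$.

\subsubsection{Removing the Character}
Let $Z=C^\varepsilon\max(1,\eta^{-1/2})$. Let $\fp,\fp'$ run over the primes with norm in $(Z,2Z]$ that divide neither $\fn$ nor $q$. There are $\gg Z/\log Z$ of them. Fix one, $\fp_0$, and write $a_\fp=a(\varpi_\fp)$. These elements commute with $g\sigma(q)$.

Substitute $y\mapsto y\varpi_\fp/\varpi_{\fp_0}$, average over $\fp$, and separate $y$ from $\fp$ in $h$ by Mellin inversion as above. This gives
\begin{equation}\label{remove}
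|P_{\omega,q}(\psi;g,h)|\ll\sup_{|x_\fp|=1}\mu\big(|\mathcal A\psi|\big),\qquad\mathcal A=\avg_\fp x_\fp a_\fp.
\end{equation}
Here $\mu=P_{\mathbf1,q}(\,\cdot\,;a_{\fp_0}^{-1}g,h_+)$ with $h_+\ge0$, so $\mu$ is a positive measure of bounded mass.

By \eqref{shift}, $\nu(a_\fp a_{\fp_0}^{-1}g)\asymp\nu(g)$. Corollary \ref{equi} therefore gives, for $u$ and $J$ as in that corollary,
\begin{equation}\label{mu}
\mu(a_\fp u)\lesssim\|u_\res\|_\infty+\eta\,[K_0(\fn):J]^{\frac12}S(u).
\end{equation}

\subsubsection{Large Values}
Let $\psi_2$ be the projection of $\psi_0\mathbf1_{|\psi_0|>Z^{1/2}}$ to $L_0^2$, and let $\psi_1=\psi_0-\psi_2$. Both lie in $L_0^2$, are $K_0(\fn)$-invariant, and have bounded $L^2$-norm. Moreover,
\[
\|\psi_2\|_1\ll Z^{-\frac12},\qquad\|\psi_1\|_\infty\ll Z^{\frac12}.
\]
Fix a smooth compactly supported $\alpha_+\ge0$ equal to $1$ on the support of $\alpha$. Positivity and \eqref{mu} give
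\begin{equation}\label{large}
\mu\big(|\mathcal A(\alpha\star\psi_2)|\big)\ll\avg_\fp\mu\big(a_\fp(\alpha_+\star|\psi_2|)\big)\lesssim Z^{-\frac12}+\eta.
\end{equation}

\subsubsection{Small Values}
Put $u=\alpha\star\psi_1$ and $e=\alpha_+\star|\psi_1|^2$. Derivatives fall on $\alpha$ and $\alpha_+$, so
\[
S(u)\ll1,\qquad|Du|^2\ll e,\qquad\|e\|_1\ll1,\qquad S(e)\ll Z^{\frac12}.
\]
For $K_0(\fn)$-invariant functions $u_1,u_2$ we have
\begin{equation}\label{avgmix}
\avg_{\fp,\fp'}\big|\langle u_1,a_\fp^{-1}a_{\fp'}u_2\rangle\big|\lesssim\|u_{1,\res}\|_2\|u_{2,\res}\|_2+Z^{-1}\|u_1\|_2S(u_2).
\end{equation}
Indeed, the pairs with $\fp=\fp'$ have proportion $\lesssim Z^{-1}$. For $\fp\ne\fp'$ the pairing is $\ll Z^{-1}|\langle u_1,T_{\fp\fp'}u_2\rangle|$, and \eqref{avg} applies to $u_2-u_{2,\res}$.

Let $u_{\fp,\fp'}=u\cdot\overline{a_\fp^{-1}a_{\fp'}u}$. It is invariant under a subgroup of index $O(Z^2)$ in $K_0(\fn)$. Apply \eqref{avgmix} to the pairs $((\chi\circ\det)u,u)$, where $\chi^2=\mathbf1$ and $\chi$ is unramified at all finite places, and to the pair $(e,e)$. This gives
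\[
\avg_{\fp,\fp'}\|(u_{\fp,\fp'})_\res\|_\infty\lesssim Z^{-1},\qquad
\avg_{\fp,\fp'}S(u_{\fp,\fp'})^2\ll\avg_{\fp,\fp'}\langle e,a_\fp^{-1}a_{\fp'}e\rangle\lesssim1.
\]
By Cauchy--Schwarz and \eqref{mu},
\begin{equation}\label{small}
\mu(|\mathcal Au|)^2\ll\avg_{\fp,\fp'}|\mu(a_\fp u_{\fp,\fp'})|\lesssim Z^{-1}+\eta Z.
\end{equation}

Combining \eqref{remove}, \eqref{large} and \eqref{small}, the period is $\lesssim Z^{-1/2}+(\eta Z)^{1/2}+\eta$. By the choice of $Z$, this is $\lesssim\eta^{1/4}+\eta$.\qed

\part{Subconvexity for \texorpdfstring{$\mathrm{GL}_2$}{GL2}}

\section{Choice of the Automorphic Data}\label{data}

\subsection{Conductors}
Define moduli $c$ and $q$ as follows. At finite places they are the conductors of $\pi$ and $\omega$. For $v\mid\infty$, let
\[
c_v=C_v(\pi)^{-1/[F_v:\mathbb R]},\qquad q_v=\max\big(c_v,\ C_v(\omega)^{-1/[F_v:\mathbb R]}\big).
\]
Then $q\mid c$, and $q$ is adapted to $\omega$. From now on put $C=|c|^{-1}$, $Q=|q|^{-1}$ and $R=C/Q$. Since $C_v(\omega)\ll C_v(\pi)$, we have $C\asymp C(\pi)$ and $Q\asymp C(\omega)$. We may assume that $C$ is large.

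Let $L$ be a parameter with $C^\varepsilon\le L\le C$. It will be both a truncation height and the length of the amplifier. Define a majorant on $X$ by
\[
\be(g)=1+\sum_{\gamma\in B(F)\backslash G(F)}\min(\hgt(\gamma g),L)\,\mathbf1_{\hgt(\gamma g)>1}.
\]
It is $K$-invariant and orthogonal to cusp forms. By \eqref{count} the sum has at most one term, so $\|\be\|_1\lesssim1$ and $\|\be\|_2^2\ll L$. Hence \eqref{temp} gives
\begin{equation}\label{env}
\langle\be,\bd\be\rangle\lesssim\Lambda^2,\qquad\Lambda:=(1+LM^{-\frac12})^{\frac12}.
\end{equation}

\subsection{A Truncated Eisenstein Series}
Let
\[
E_z(g)=\zeta_F(1+2z)\sum_{\gamma\in B(F)\backslash G(F)}\hgt(\gamma g)^{\frac12+z},
\]
continued meromorphically in $z$. It is regular at $z=0$, where its constant term has the form $\hgt^{1/2}(c_1\log\hgt+c_2)$.

The Whittaker function of $E_z$ factors as $W_{z,\infty}\prod_{v<\infty}W_{z,v}$. We normalize $W_{z,v}(a(\delta_v^{-1}))=1$, where $\delta_v$ generates the different. Then $W_{z,\infty}$ is a constant times $D_F^{-z}$ times the Archimedean Jacquet integral. In particular, $W_{0,\infty}(a(y))$ is a nonzero multiple of $|y|^{1/2}$ times a product of Bessel functions $K_0$, so it never vanishes.

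Fix a smooth function $\rho$ equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Put
\[
k(Y)=Y^{\frac12}(c_1\log Y+c_2)\rho(Y/L),\qquad
E^\sharp(g)=\sum_{\gamma\in B(F)\backslash G(F)}k(\hgt(\gamma g)).
\]
Mellin inversion gives
\begin{equation}\label{tail}
E^\sharp=\int_{(1/2+\varepsilon)}\widetilde k(z)E_z\,dz,\qquad
\widetilde k(z)\lesssim_m L^{-\frac12}|z|^{-m}\quad\text{for all }m,
\end{equation}
where $\widetilde k$ includes the factor $\zeta_F(1+2z)^{-1}$.

Let $\Theta$ be the projection of the bounded function $E_0-E^\sharp$ to $L_0^2$. It is $K$-invariant, and it lies in the continuous spectrum together with its derivatives. The Fourier expansion on a Siegel set gives
\begin{equation}\label{theta}
|D\Theta|^2\lesssim\be.
\end{equation}

\subsection{An Incomplete Eisenstein Series}\label{incomplete}
For $k\in K_f$ put $\xi(k)=\prod_{v\mid q}\omega_v(k_{22})\mathbf1_{\OO_v^\times}(k_{22})$. Let $C^{-\varepsilon}\le H\le L$, and let $\alpha$ be a test function supported near $(1,0)\in\mathbb R_{>0}\times F_\infty$. Define
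\[
f\big(z\,n\,a(y)\,k\,\bar n(x)\big)=\omega(z)\xi(k)H^{\frac12}\alpha(|y|/H,x)
\]
for $z$ central, $n\in N(\A)$, $y\in\A^\times$, $k\in K_f$ and $x\in F_\infty$, and put $f=0$ elsewhere. Let
\[
\EE(g)=\sum_{\gamma\in B(F)\backslash G(F)}f(\gamma g),\qquad\EE^\circ=\EE-\EE_\res.
\]
The function $f$ is supported where $\hgt\asymp H$, so \eqref{count} gives $|\EE|^2\lesssim\be$. In particular, $\|\EE^\circ\|_2\lesssim1$.

\subsection{The Cusp Form}
Let $V$ lie in a bounded subset of $C_c^\infty([1,2])$. Fix $\beta_0\in C_c^\infty(F_\infty^\times)$ with integral $1$ over each fibre $|y|=Y$, $1\le Y\le2$. Let $\phi\in\pi$ have Whittaker function $W_\infty\prod_{v<\infty}W_v$, where $W_v$ is the newvector with $W_v(a(\delta_v^{-1}))=1$, and
\begin{equation}\label{kir}
W_\infty(a(y))\,W_{0,\infty}(a(-y))\,|y|^{-\frac12}=V(|y|)\beta_0(y).
\end{equation}
This is possible because the Kirillov model contains $C_c^\infty(F_\infty^\times)$.

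\begin{lemma}\label{newvector}
For every operator $D$ on $B_\infty^-$, we have $\|D\,a(c)\phi\|_2\lesssim1$.
\end{lemma}
\begin{proof}
The Rankin--Selberg norm formula \cite[\S2.5]{Wu14} and \eqref{RS} give $\|\phi\|_2\lesssim\|W_\infty\|_{L^2(F_\infty^\times)}$, for any choice of $W_\infty$. Let $E_{ij}$ be the standard basis of $\mathfrak{gl}_2$. Then $a(c)^{-1}Da(c)$ is a bounded polynomial in the operators $E_{11}$ and $c_vE_{21}$, $v\mid\infty$. It suffices to show that these act on the Kirillov model by differential operators whose coefficients, with their derivatives, are bounded on compact sets.

Let $v$ be real, and let $(\mu_1,\mu_2)$ be the infinitesimal character of $\pi_v$. Then $E_{11}=y\partial_y$ and $E_{12}=2\pi iy$. The Casimir relation reads
\[
E_{12}E_{21}=-(E_{11}-\tfrac12-\mu_1)(E_{11}-\tfrac12-\mu_2).
\]
Since $(1+|\mu_1|)(1+|\mu_2|)\ll c_v^{-1}$, the claim follows.

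At a complex place the complexified Lie algebra is $\mathfrak{gl}_2\oplus\mathfrak{gl}_2$. The same relation and the same inequality hold in each summand, with the variables $y$ and $\bar y$ respectively.
\end{proof}

\section{From Central Values to Periods}\label{lower}

\begin{prop}\label{period}
We have
\[
|L(1/2,\pi)|^2\lesssim C^{\frac12}\Big(L^{-\frac12}+\sup\big|\langle\phi'\cdot a(c)\Theta',\EE\rangle\big|\Big).
\]
The supremum is over unit vectors $\phi'\in\pi$ that are $K_v$-invariant at all finite $v\nmid c$, derivatives $\Theta'=D\Theta$, and series $\EE$ as in \S\ref{incomplete}. The order of smoothness of $\alpha$ may be prescribed in advance.
\end{prop}

\subsection{The Rankin--Selberg Integral}
Put
\begin{gather*}
\widetilde V_z(s)=\int_{F_\infty^\times}W_\infty(a(y))W_{z,\infty}(a(-y))|y|^{s-\frac12}d^\times y,\\
\Sigma_z(Y)=\frac1{2\pi i}\int_{(3)}\frac{L(\frac12+s+z,\pi)L(\frac12+s-z,\pi)}{L(1+2s,\omega)}\,\widetilde V_z(s)Y^s\,ds.
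\end{gather*}
By \eqref{kir}, $\widetilde V_0$ is the Mellin transform of $V$. For an automorphic function $U$ with central character $\omega$, let
\[
\mathcal H(U;H)=H^{-\frac12}\int_{K_f}\int_{\substack{y\in F^\times\backslash\A^\times\\|y|=H}}U_N(a(y)k)\overline{\xi(k)}\,d^\times y\,dk.
\]

\begin{lemma}\label{RSlemma}
Let $\epsilon=\prod_{v\mid c}(1+p^{-1})^{-1}$. For $z=0$ or $\operatorname{Re}z=1/2+\varepsilon$,
\[
\mathcal H\big(a(c)(\phi E_z);H\big)=\epsilon\,(D_FC)^{-\frac12}\,\Sigma_z(D_FC/H).
\]
\end{lemma}
\begin{proof}
Integrate the left side against $H^s\,d^\times H$, with $\operatorname{Re}s$ large. The Fourier expansions of $\phi$ and $E_z$ give $|c_\infty|^{1/2-s}\widetilde V_z(s)\prod_{v<\infty}\Psi_v$, where
\[
\Psi_v=\int_{F_v^\times}\int_{K_v}\mathcal W(a(y)ka(c_v))\overline{\xi(k)}|y|^{s-\frac12}dk\,d^\times y,
\qquad\mathcal W(g)=W_v(g)W_{z,v}(a(-1)g).
\]
By Mellin inversion, it suffices to show that
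\begin{equation}\label{local}
L_v(1+2s,\omega)\Psi_v=\epsilon_v|c_v\delta_v|^{\frac12-s}L_v(\tfrac12+s+z,\pi)L_v(\tfrac12+s-z,\pi),
\end{equation}
where $\epsilon_v$ is the factor of $\epsilon$ at $v$. For $v\nmid c$ this is the unramified Rankin--Selberg identity.

Let $c_v=\varpi^j$ with $j\ge1$. Put $\Phi=\mathbf1_{\fp^j}\otimes\overline\omega_v\mathbf1_{\OO_v^\times}$ if $v\mid q$, and $\Phi=\mathbf1_{\fp^j}\otimes\mathbf1_{\OO_v}$ otherwise. The left side of \eqref{local} equals
\[
|c_v|^{-\frac12-s}\int_{N(F_v)\backslash G(F_v)}\mathcal W(g)\Phi((0,1)g)|\det g|^{\frac12+s}dg.
\]
To see this, substitute $g\mapsto ga(c_v)$ and integrate over the centre.

If $v\nmid q$, the part $\mathbf1_{\fp^j}\otimes\mathbf1_\fp$ of $\Phi$ is $K_0(\fp^{j-1})$-invariant. It contributes nothing, because $W_{z,v}$ is spherical and $\pi_v$ has no nonzero vector fixed by that group. In both cases the remaining integral is
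\[
\operatorname{vol}K_0(\fp^j)\int_{F_v^\times}\mathcal W(a(y))|y|^{s-\frac12}d^\times y.
\]
The volume is $\epsilon_v|c_v|$. Since $W_v(a(\delta_v^{-1}\varpi^i))=\lambda_\pi(\fp)^ip^{-i/2}$ for $i\ge0$, and vanishes for $i<0$, we obtain \eqref{local}.
\end{proof}

\subsection{Proof of Proposition \ref{period}}
Apply the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK04} to $L(s,\pi)^2$. It is uniform in $\pi$ because $\vartheta<1/2$. After a smooth dyadic partition it gives
\[
|L(1/2,\pi)|^2\lesssim1+\sup_{V,\ Y\le C^{1+\varepsilon}}\Big|\sum_\fa\frac{(\lambda_\pi*\lambda_\pi)(\fa)}{N_F(\fa)^{1/2}}V\Big(\frac{N_F(\fa)}Y\Big)\Big|,
\]
with $V$ in a bounded subset of $C_c^\infty([1,2])$. The inner sum equals
\[
\sum_{\mathfrak b}\omega(\mathfrak b)N_F(\mathfrak b)^{-1}\Sigma_0\big(Y/N_F(\mathfrak b)^2\big),
\]
and $\Sigma_0$ vanishes below $1/2$. It is therefore enough to bound $\Sigma_0(Y)$ for $Y\le C^{1+\varepsilon}$.

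By \eqref{RS}, $L(s,\pi)\lesssim1$ for $\operatorname{Re}s\ge1+\varepsilon$. Moving the contour to $\operatorname{Re}s=1/2+\varepsilon$ gives $\Sigma_0(Y)\lesssim Y^{1/2}$. So we may assume that $H=D_FC/Y$ lies in $[C^{-\varepsilon},L]$.

Next let $\operatorname{Re}z=1/2+\varepsilon$. The Jacquet integral and its derivatives converge absolutely there, so $\widetilde V_z(s)\ll_m|z|^{O(m)}(1+|s|)^{-m}$ in vertical strips. Move the contour to $\operatorname{Re}s=\varepsilon$, and apply the convexity bound to $L(1/2+s-z,\pi)$. This gives $\Sigma_z(Y)\lesssim C^{1/2}|z|^{O(1)}$.

Now $E_0$ is the sum of $\Theta$, $E^\sharp$ and a combination of characters. The characters contribute nothing to $\mathcal H$, since $\phi$ is cuspidal. Lemma \ref{RSlemma} and \eqref{tail} yield
\[
\Sigma_0(Y)\lesssim C^{\frac12}\big(L^{-\frac12}+|\mathcal H(U;H)|\big),\qquad U=a(c)(\phi\Theta).
\]

Finally, apply \eqref{par} on $B_\infty^-$ to $U$, using the measure $d^\times y\,dx$ on $a(y)\bar n(x)$. The Haar measure on $N(\A)\backslash\overline G(\A)$ is a constant multiple of $|y|^{-1}d^\times y\,dk\,dx$ in the coordinates $a(y)k\bar n(x)$. Unfolding therefore gives
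\[
\mathcal H(U;H)=\sum_i\langle D_iU,\EE_i\rangle,
\]
where $\EE_i$ is the series attached to a constant multiple of the test function
\[
(Y,x)\longmapsto Y\int_{y\in F_\infty^\times,\ |y|=Y}\overline{\alpha_i(a(y)\bar n(x))}\,d^\times y.
\]
By the Leibniz rule, \eqref{contract} and Lemma \ref{newvector}, each $D_iU$ is a sum of boundedly many products $\phi'\cdot a(c)\Theta'$ with $\|\phi'\|_2\lesssim1$.\qed

\section{An Upper Bound for the Correlation of Two Eisenstein Series}\label{upper}

Let $\fn$ be prime to $c$, and let $\varphi\in L_0^2$ be $K_0(\fn)$-invariant. Put
\[
I^\circ=\int_X a(c)\varphi\cdot\EE^\circ\,\overline{\bd\EE^\circ}.
\]
In this section $c$ may be any modulus with $q\mid c$.

\begin{prop}\label{corr}
With $\Lambda$ as in \eqref{env} and $\Delta$ as in Proposition \ref{torus},
\begin{align}
I^\circ&\lesssim\Lambda\,|c/q|^\kappa S(\varphi),\label{first}\\
I^\circ&\lesssim\big(M^{-\frac14}\Delta\,|c/q|^\kappa+L^{\frac12}|c|^\kappa\big)S(\varphi).\label{second}
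\end{align}
\end{prop}

\subsection{The Residual Part}
Let $I$ be the same integral with $\EE$ in place of $\EE^\circ$. By unfolding, $\langle\EE,\chi\circ\det\rangle$ vanishes unless $\chi=|\cdot|^{i\tau}$ and $\omega=|\cdot|^{2i\tau}$ for some real $\tau$. In that case integration by parts shows that it is $\lesssim_m(1+|\tau|)^{-m}$, whereas each derivative of $\EE$ or of $\chi\circ\det$ costs $O(1+|\tau|)$.

Thus $\EE\,\overline{\EE_\res}$ is $K_f$-invariant, and $S(\EE\,\overline{\EE_\res})\lesssim1$. Also $\bd\EE_\res$ is a unimodular multiple of $\EE_\res$, and $|\EE_\res|$ is constant. By \eqref{mix}, $I-I^\circ\lesssim|c|^\kappa S(\varphi)$. It suffices to prove both bounds for $I$.

\subsection{Proof of \eqref{first}}
Write $I=\int_X a(c/q)\varphi\cdot U$, where $U=a(q)^{-1}(\EE\,\overline{\bd\EE})$. For $v\mid c$, the function $f$ is right-invariant under $n(q_v\OO_v)$. Hence $U$ is invariant under $n(\OO_v)$.

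At infinity, the bottom row of $\bar n(x_0)n(qx)$ is $(x_0,1+qxx_0)$. Since $q$ is adapted to $\omega$, the $x$-derivatives of $n(q_\infty x)\EE$ at $x=0$ are $\lesssim\be^{1/2}$. By \eqref{env}, $\|DU\|_2\lesssim\Lambda$ for operators $D$ on $N(F_\infty)$.

Apply \eqref{par} on $N(F_\infty)$ to $U$, and move all the unipotent averages onto $a(c/q)\varphi$. At a finite place with $c_v/q_v=\varpi^j$ this produces the operator $p^{-j}U_j$. By \eqref{UT} and \eqref{ram}, it saves $p^{-j\kappa}$. At infinity, Lemma \ref{smooth} with $q=0$ saves $|c_\infty/q_\infty|^\kappa$. Cauchy--Schwarz now gives \eqref{first}.\qed

\subsection{Proof of \eqref{second}}
Suppose that $c_v=\varpi^j$ with $j\ge1$, and that $v\nmid q$. Then $\EE\,\overline{\bd\EE}$ is $K_v$-invariant, so $a(c_v)\varphi$ may be replaced by its $K_v$-average
\[
p^{-\frac j2}(1+p^{-1})^{-1}\big(T_{\fp^j}-p^{-1}T_{\fp^{j-2}}\big)\varphi.
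\]
By \eqref{ram}, this gains the required factor $|c_v|^\kappa$. We may therefore assume that $c$ and $q$ have the same prime divisors.

The group $\overline G(F)$ has two orbits on pairs of cosets of $B(F)$. Hence $I=I_0+I_1$, where
\begin{align*}
I_0&=\int_{N(\A)A(F)\backslash\overline G(\A)}\varphi_N(ga(c))\,f(g)\overline{f(g\bd)}\,dg,\\
I_1&=\int_{A(F)\backslash\overline G(\A)}\varphi(ga(c))\,f(wg)\overline{f(g\bd)}\,dg.
\end{align*}
Both converge absolutely, since $\sum_\gamma|f(\gamma g)|$ is bounded.

\subsubsection{The Constant Term}
On the support of $f$ we have $\hgt(ga(c))\asymp H|c|$. Moreover, the usual bound for the Harish-Chandra spherical function gives
\[
\int|f(g)f(g\bd)|\,dg\ll\int_K\hgt(k\bd)^{\frac12}dk\lesssim M^{-\frac12}.
\]
By \eqref{const}, $I_0\lesssim(H|c|)^{1/2}S(\varphi)\le L^{1/2}|c|^\kappa S(\varphi)$.

\subsubsection{The Torus Periods}
We write $I_1$ as an integral over $g\in A(\A)\backslash\overline G(\A)$ of integrals over $A(F)\backslash A(\A)$. For $v\nmid\fn$, we choose representatives on the support of the integrand as follows.
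\begin{itemize}
\item If $v\mid q$ or $v\mid\infty$, the rows of $g_v$ are proportional to $(x_1,1)$ and $(x_2,1)$, with $x_1,x_2$ integral or small respectively. We take $g_v=n(1)a(t_v)\bar n(x_2)$, where $t_v=x_1-x_2$.
\item At the other finite places, the Iwasawa decomposition gives either $g_v\in K_v$, in which case we put $t_v=1$, or $g_v\in n(1)a(t_v)K_v$ with $t_v\in\fp$.
\end{itemize}
Dropping unit factors at the finite places, we obtain a modulus $t$ prime to $\fn$. Let $\ft$ be its ideal, and let $g_\fn$ be the component of $g$ at the places dividing $\fn$. Then
\[
\varphi(a(y)ga(c))=\varphi'\big(a(y)g_\fn\sigma(tc)\big),
\]
where $\varphi'=\bar n(c_\infty x_{2,\infty})\varphi$ is a bounded Archimedean translate of $\varphi$.

For $v\nmid\fn$, the local heights of $wg_v$ and $g_v$ are both $|t_v|_v$, up to bounded factors at infinity. At the places dividing $\fn$, define an integral ideal $\fs\mid\fn^\infty$ by
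\[
|\fs|_v=\frac{|\det g_v|_v}{\|(1,0)g_v\|_v\,\|(0,1)g_v\bd_v\|_v}.
\]
Then $\hgt(wg)\hgt(g\bd)\asymp M|t|^2N_F(\fs)^{-2}$. On the support of the integrand this product is $\asymp H^2$, so
\begin{equation}\label{support}
|t_\infty|\asymp N_F(\fs\ft)/Z,\qquad Z:=M^{\frac12}/H.
\end{equation}
In particular, $N_F(\fs\ft)\ll Z$.

Choose $y_0\in F_\infty^\times$ so that $wa(y_0)g$ and $a(y_0)g\bd$ both have height $\asymp H$. Since $wa(y)=y\cdot a(y^{-1})w$, we have
\[
f\big(wa(yy_0)g\big)\overline{f\big(a(yy_0)g\bd\big)}=H\,\omega(y)h(|y|)
\]
for a test function $h$. The inner integral is therefore $H\,P_{\omega,tc}(\varphi';g',h)$, with base point $g'=a(y_0)g_\fn$. Both $wg'$ and $g'\bd$ have height $\asymp H/|t|$, so $\nu(g')\lesssim1$.

Apply Proposition \ref{torus}. The Hecke relations write $T_{\fa_1\fa_2}$ as a signed sum of the products $T_{\fa_1/\mathfrak b}T_{\fa_2/\mathfrak b}$, over squarefree common divisors $\mathfrak b$. We use \eqref{ram} on the factors dividing $c/q$. The inner integral is then
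\begin{equation}\label{inner}
\lesssim H\Delta\,|c/q|^\kappa N_F(\ft)^{-\frac12}\sum_{\fa\mid\ft}S(T_\fa\varphi).
\end{equation}

\subsubsection{The Outer Integral}
We bound the measure of the set of $g\in A(\A)\backslash\overline G(\A)$ in the support with given $\fs$ and $\ft$.
\begin{itemize}
\item For finite $v\nmid\fn$ and $j\ge1$, the image of $n(1)a(\varpi^j)K_v$ has measure $[\OO_v^\times:1+\fp^j]\le p^j$. These places contribute at most $N_F(\ft)$.
\item At infinity the measure is a multiple of $|t_\infty|^{-2}dt_\infty\,dx_2$. By \eqref{support}, it contributes $\lesssim Z/N_F(\fs\ft)$.
\item Let $\fp^l\,\|\,\fn$. Scale the rows of $g_v$ to be $(x_1,x_2)$ and $(\varpi^ly_1,y_2)$, with $(x_1,x_2)$ and $(y_1,y_2)$ primitive. Then $|\fs|_v=|x_1y_2-\varpi^lx_2y_1|_v$, and the measure is $\asymp p^{-l}|\fs|_v^{-2}dx\,dy$. A congruence condition on $x_1y_2$ modulo $\fp^j$ defines a subset of $\OO_v^2$ of relative measure at most $(j+1)p^{-j}$. These places therefore contribute $\lesssim N_F(\fs)/M$.
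\end{itemize}
The total measure is $\lesssim Z/M$, and there are $\lesssim1$ choices of $\fs$. By \eqref{inner} and \eqref{avg},
\[
I_1\lesssim\frac{HZ}M\,\Delta\,|c/q|^\kappa\sum_{\substack{N_F(\ft)\ll Z\\(\ft,\fn)=1}}N_F(\ft)^{-\frac12}\sum_{\fa\mid\ft}S(T_\fa\varphi)
\lesssim M^{-\frac12}Z^{\frac12}\Delta\,|c/q|^\kappa S(\varphi).
\]
Since $Z\lesssim M^{1/2}$, this proves \eqref{second}.\qed

\section{Proof of the Main Results}\label{final}

\subsection{Amplification}
Let $\phi'$, $\Theta'$ and $\EE$ be as in Proposition \ref{period}, and put $\mathcal V=\overline{a(c)\Theta'}\,\EE^\circ$. Since $\Theta'$ is orthogonal to cusp forms, $\EE_\res$ does not contribute to the period. Thus
\[
\langle\phi'\cdot a(c)\Theta',\EE\rangle=\langle\phi',\mathcal V\rangle.
\]
Define
\[
\mathcal D=\min\big\{L^2R^{-\kappa},\ L^{\frac32}R^{-\kappa}Q^{-\frac\kappa4}+L^3C^{-\kappa}\big\}.
\]

\begin{lemma}\label{heckecorr}
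If $\mathfrak m$ is prime to $c$ and $N_F(\mathfrak m)\le16L^4$, then
\[
\langle\mathcal V,T_{\mathfrak m}\mathcal V\rangle\lesssim N_F(\mathfrak m)^{-\frac12}+\mathcal D.
\]
\end{lemma}
\begin{proof}
Decomposing $T_{\mathfrak m}$ into double cosets gives
\[
\langle\mathcal V,T_{\mathfrak m}\mathcal V\rangle\lesssim N_F(\mathfrak m)^{-\frac12}\sum_{\fn\mathfrak b^2=\mathfrak m}M\,|\langle\mathcal V,\bd\mathcal V\rangle|.
\]
It suffices to prove that $\langle\mathcal V,\bd\mathcal V\rangle\lesssim M^{-1}+M^{-1/2}\mathcal D$. We have
\[
\langle\mathcal V,\bd\mathcal V\rangle=\int_Xa(c)\varphi\cdot\EE^\circ\,\overline{\bd\EE^\circ},\qquad\varphi=\overline{\Theta'}\,\bd\Theta'.
\]
Both $\Theta'$ and $\EE^\circ$ lie in the continuous spectrum and have norm $\lesssim1$. Applying \eqref{temp} to each of them shows that $\varphi_\res$ contributes $\lesssim M^{-1}$.

By \eqref{theta} and \eqref{env}, $S(\varphi)\lesssim\Lambda$. Apply Proposition \ref{corr} to $\varphi-\varphi_\res$. After multiplication by $M^{1/2}$, its contribution is
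\[
\lesssim\Lambda M^{\frac14}\min\Big\{\Lambda M^{\frac14}R^{-\kappa},\ M^{\frac18}R^{-\kappa}Q^{-\frac\kappa4}+\big(M^{\frac12}+M^{\frac14}L^{\frac12}\big)C^{-\kappa}\Big\}.
\]
Since $M\le16L^4$ and $\Lambda M^{1/4}\ll L$, this is $\lesssim\mathcal D$.
\end{proof}

Let $\fp$ run over the primes with norm in $(L,2L]$ that do not divide $c$. Since $\lambda_\pi(\fp)^2-\lambda_\pi(\fp^2)=\omega(\fp)$, we can choose $\mathfrak l_\fp\in\{\fp,\fp^2\}$ with $|\lambda_\pi(\mathfrak l_\fp)|\ge1/2$. Choose $|x_\fp|=1$ with $x_\fp\lambda_\pi(\mathfrak l_\fp)>0$, and put $T=\sum_\fp x_\fp T_{\mathfrak l_\fp}$. Then $T\phi'=\lambda\phi'$ with $\lambda\gg L/\log L$.

By the Hecke relations, $TT^*$ is a combination, with bounded coefficients, of operators $T_{\mathfrak m}$ with $N_F(\mathfrak m)\le16L^4$. There are $O(L)$ terms from equal primes. There are $O(L^2)$ terms from distinct primes, and these have $N_F(\mathfrak m)\ge L^2$. Cauchy--Schwarz and Lemma \ref{heckecorr} give
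\[
\lambda^2|\langle\phi',\mathcal V\rangle|^2\le\langle\mathcal V,TT^*\mathcal V\rangle\lesssim L+L^2\mathcal D.
\]
With Proposition \ref{period}, we conclude that
\begin{equation}\label{amplified}
|L(1/2,\pi)|^4\lesssim C\,(L^{-1}+\mathcal D).
\end{equation}

\subsection{Proof of Theorem \ref{thmA}}
We have $\mathcal D\lesssim L^{-1}$ for each of the choices
\[
L=C^\varepsilon R^{\frac\kappa3},\qquad L=C^\varepsilon\min\big\{R^{\frac{2\kappa}5}Q^{\frac\kappa{10}},\ C^{\frac\kappa4}\big\}.
\]
Substituting them into \eqref{amplified} gives the two bounds in \eqref{main}.\qed

\subsection{Proof of Corollary \ref{cor1}}
Since $RQ=C$ and $R\ge1$, the second entry of the minimum in \eqref{main} is $\ll C^{-\kappa/40}$. This proves the case $j=0$.

Apply that case to $\pi\otimes|\cdot|^{it}$, whose conductor is $\ll C(1+|t|)^{2[F:\mathbb Q]}$. The Phragm\'en--Lindel\"of principle extends the bound to $|s-1/2|\le\varepsilon$ at the cost of $C^{O(\varepsilon)}$. Cauchy's formula then gives the derivatives.\qed

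\subsection{Proof of Corollary \ref{cor2}}
Put $r=R^\kappa$ and $\mathcal B=r^{-1/15}Q^{-1/120}$, and recall that $\kappa>1/3$. If $r\ge Q^{1/2}$, then $r^{-1/12}\le\mathcal B$. If $r\le Q^{1/2}$, then
\[
r^{-\frac1{10}}Q^{-\frac\kappa{40}}\le\mathcal B,\qquad
C^{-\frac\kappa{16}}=r^{-\frac1{16}}Q^{-\frac\kappa{16}}\le r^{-\frac1{15}}Q^{\frac1{480}-\frac1{48}}\le\mathcal B.
\]
So \eqref{main} implies \eqref{yang}.

After division by $C^{1/4+\varepsilon}$, the six bounds of \cite[Theorem B]{Yan26} are, in order,
\[
\mathcal B,\quad r^{-\frac1{22}}Q^{-\frac1{88}},\quad r^{-\frac2{31}}Q^{-\frac1{124}},\quad r^{-\frac1{21}}Q^{-\frac1{84}},\quad r^{-\frac1{12}},\quad r^{-\frac1{16}}Q^{-\frac1{128}}.
\]
The first and fifth appear in \eqref{yang}, and the third and sixth are always at least $\mathcal B$. The second is asserted there only for $r\gg Q^{1/7}$, where its ratio to $\mathcal B$ is $(r^7/Q)^{1/330}\gg1$. The fourth is asserted only for $r\gg Q^{5/22}$, where its ratio to $\mathcal B$ is $r^{2/105}Q^{-1/280}\gg Q^{1/231-1/280}\ge1$.\qed

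\begin{thebibliography}{Yan26}

\bibitem[BB11]{BB11} V.~Blomer and F.~Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011).

\bibitem[BK19]{BK19} V.~Blomer and R.~Khan, \emph{Uniform subconvexity and symmetry breaking reciprocity}, J. Funct. Anal. 276 (2019).

\bibitem[Bru06]{Bru06} F.~Brumley, \emph{Second order average estimates on local data of cusp forms}, Arch. Math. 87 (2006).

\bibitem[DFI02]{DFI02} W.~Duke, J.~Friedlander and H.~Iwaniec, \emph{The subconvexity problem for Artin $L$-functions}, Invent. Math. 149 (2002).

\bibitem[GJ79]{GJ79} S.~Gelbart and H.~Jacquet, \emph{Forms of $\mathrm{GL}(2)$ from the analytic point of view}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem[HY26]{HY26} P.~Humphries and L.~Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451.

\bibitem[IK04]{IK04} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

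\bibitem[JN19]{JN19} S.~Jana and P.~D. Nelson, \emph{Analytic newvectors for $\mathrm{GL}_n(\mathbb R)$}, arXiv preprint, 2019.

\bibitem[Mic04]{Mic04} P.~Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points}, Ann. of Math. 160 (2004).

\bibitem[MV10]{MV10} P.~Michel and A.~Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Nel21]{Nel21} P.~D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem[Ven10]{Ven10} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\bibitem[Wu14]{Wu14} H.~Wu, \emph{Burgess-like subconvex bounds for $\mathrm{GL}_2\times\mathrm{GL}_1$}, Geom. Funct. Anal. 24 (2014).

\bibitem[Wu22]{Wu22} H.~Wu, \emph{Explicit subconvexity for $\mathrm{GL}_2$}, arXiv:1812.04391.

\bibitem[Yan23]{Yan23} L.~Yang, \emph{Relative trace formula and twisted $L$-functions: the Burgess bound}, arXiv:2305.10719.

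\bibitem[Yan26]{Yan26} L.~Yang, \emph{Symmetric spectral reciprocity for $\mathrm{GL}(2)$ and uniform subconvexity}, arXiv:2607.04476.

\end{thebibliography}

\end{document}
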